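\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\bepr}{\noindent{\em Proof.} }
\newcommand{\enpr}{\hfill\rule{.5em}{.5em}\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ba}{{\bf a}}
\newcommand{\one}{{\bf 1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rque}{Remark}[section]

\begin{document}

\title{Compensated Integrability, oscillating fluxes and the failure of the Lions--Perthame--Tadmor conjecture at finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lions, Perthame and Tadmor proved that entropy solutions of a scalar conservation law, whose $C^2$ flux is non-degenerate of order $\alpha$, gain almost $\frac\alpha{2+\alpha}$ derivatives. They conjectured a gain of almost $\alpha$. We disprove this in every dimension and for every $\alpha<1$, with fluxes of any smoothness below $C^{1+1/\alpha}$. In one dimension, Serre's determinant inequality yields the optimal exponent in each of these classes; for $C^2$ fluxes it is $\frac\alpha{2-\alpha}$. In several dimensions the optimal exponent is strictly smaller. We improve the bound of 1994 there, and determine the exponent up to $O(\alpha^4)$.
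\end{abstract}

\paragraph{Keywords:} Scalar conservation laws, regularizing effect, Div-BV tensors, velocity averaging.

\paragraph{2020 Mathematics subject classification:} 35L65, 35B65, 35L67

\paragraph{Notations:} A point of space-time is $x=(t,y)\in\R^n$, with $n=1+d$. The Lebesgue measure of $E$ is $|E|$, and $\|\cdot\|_{\cal M}$ is the total mass of a measure. When $\beta$ is not an integer, $C^\beta$ is a H\"older class. The positive constants $c,C$ may change from line to line, and $X\approx Y$ means $cY\le X\le CY$.

Given an interval $I$ and a curve $a:I\to\R^d$, we write
$$[a]_{\alpha,I}:=\sup_{\tau\in\R,\ |\xi|=1,\ \delta>0}\delta^{-\alpha}\,\big|\{v\in I:\ |\tau+\xi\cdot a(v)|\le\delta\}\big|.$$
This quantity is subadditive in $I$, and does not change when a constant is added to $a$.

\section{Introduction}

A symmetric tensor $S$ over $\R^n$ is called {\em Div-BV} when its entries and the divergences $({\rm Div}\,S)_i$ of its rows are finite measures. In his study of mixed determinants, Serre gave Compensated Integrability a multiplicative form, in which each row is measured separately.

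\begin{thm}[{\cite[Theorem 2.1]{Ser}}]\label{th:Serre}
Every positive semi-definite Div-BV tensor satisfies
$$\int_{\R^n}(\det S)^{\frac1{n-1}}dx\le C_n\prod_{i=1}^n\|({\rm Div}\,S)_i\|_{\cal M}^{\frac1{n-1}}.$$
\end{thm}

When $S$ is a superposition of rank-one tensors, multi-linearity turns $\det S$ into a sum of squared correlations of velocities. This is used in \cite{Ser} for a gas and its shifted copies. We apply it to the characteristic velocities $a=A'$ of a scalar conservation law
\begin{equation}\label{eq:scl}
\partial_tu+{\rm div}_yA(u)=0,\qquad t>0,\quad y\in\R^d.
\end{equation}
By a {\em solution} we mean a bounded entropy solution in the sense of Kru\v zkov, normalized by $0\le u\le1$. The flux is {\em non-degenerate of order $\alpha$} if
\begin{equation}\label{eq:nd}
[a]_{\alpha,[0,1]}<\infty.
\end{equation}
Since $a$ is bounded, this is the usual condition, in which $\tau^2+|\xi|^2=1$.

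\begin{thm}[{\cite[Theorem 4]{LPT}}]\label{th:LPT}
If $A\in C^2$ satisfies (\ref{eq:nd}), then every solution belongs to $W^{s,1}_{loc}((0,\infty)\times\R^d)$ for $s<\frac\alpha{2+\alpha}$.
\end{thm}

Lions, Perthame and Tadmor conjectured that (\ref{eq:nd}) gives every $s<\alpha$; see also \cite{TT,Jun}. One cannot go beyond $\alpha$ \cite{DW,Jun}. For $d=1$, the conjecture is known for convex fluxes with a power-like degeneracy \cite{BGJ}, and under restrictions on the inflection points \cite{Jab,Mar}. In several dimensions, Tadmor and Tao \cite{TT} reached $\frac\alpha{1+2\alpha}$, and Gess and Lamy \cite{GL} obtained other improvements. Both works add hypotheses on $a'$. Under those of Theorem \ref{th:LPT} alone, we know of no improvement since 1994.

\bigskip

This paper shows that the conjecture is false, and looks for what replaces it. The right exponent comes out of Theorem \ref{th:Serre}. In the tensor attached to (\ref{eq:scl}), the determinant sees the {\em variance} of $a$, which is what (\ref{eq:nd}) controls. The divergence of the second row sees the {\em total variation} of $a$, which is much larger if $a$ oscillates. For $a\in C^\beta$, the competition between them produces the number
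\begin{equation}\label{eq:q}
q:=\frac1\alpha+\frac1{\alpha\beta}-1.
\end{equation}

\begin{thm}\label{th:oned}
Let $d=1$, $0<\alpha<1$ and $1\le\beta\le\frac1\alpha$. Let $A\in C^{1+\beta}$ satisfy (\ref{eq:nd}). Then every solution satisfies, for $t,w>0$ and $0<h\le R$,
\begin{equation}\label{eq:oned}
\big|\{y\in(-R,R):\ |u(t,y+h)-u(t,y)|>w\}\big|\le C\left(1+\frac Rt\right)\frac h{w^q}\,.
\end{equation}
In particular $u(t)\in W^{s,q}_{loc}(\R)$ and $u\in W^{s,1}_{loc}((0,\infty)\times\R)$ for every $s<\frac1q$.
\end{thm}

We have $\frac1q<\alpha$ exactly when $\beta<\frac1\alpha$. This loss is real.

\begin{thm}\label{th:false}
Let $d\ge1$, $0<\alpha<1$, $1\le\beta<\frac1\alpha$ and $s>\frac1q$. There exist a flux $A\in C^{1+\beta}$ satisfying (\ref{eq:nd}), and a compactly supported solution, such that $u\notin W^{s,1}_{loc}((0,\infty)\times\R^d)$. Moreover $u(t)\notin W^{s,1}(\R^d)$ for every $t\in[0,1]$.
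\end{thm}

Thus the conjecture fails in every class $C^k$ with $k$ finite, once $\alpha<\frac1{k-1}$. In one dimension, it holds in $C^{1+\beta}$ if and only if $\beta\ge\frac1\alpha$. An explicit counterexample is $A(v)=v^5\sin\frac1v$, see Remark \ref{r:expl}. A proof of the conjecture was announced in the preprint \cite{Ann}; by Theorem \ref{th:false}, any such proof needs more than the hypotheses of Theorem \ref{th:LPT}.

\bigskip

Let us return to $C^2$ fluxes. Denote by $s_d(\alpha)$ the supremum of the exponents $s$ for which the conclusion of Theorem \ref{th:LPT} holds, for all such fluxes and all solutions. The two results above say that
$$s_1(\alpha)=\frac\alpha{2-\alpha}\,.$$
In several dimensions, shocks can be corrugated, and the answer is different.

\begin{thm}\label{th:multi}
Let $d\ge2$ and $0<\alpha<1$. Then
\begin{equation}\label{eq:upper}
s_d(\alpha)\le\frac\alpha{1+(1-\alpha)(1+2\alpha)}<s_1(\alpha).
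\end{equation}
If $\alpha\le\frac23$, then
\begin{equation}\label{eq:lower}
s_d(\alpha)\ge s_*(\alpha):=\frac\alpha{1+\sqrt{(1-\alpha)(1+3\alpha)}}\,.
\end{equation}
\end{thm}

For $\alpha>\frac23$ we keep the bound $s_*(\frac23)=\frac13$. Hence Theorem \ref{th:LPT} is improved for every $\alpha<1$. The bounds (\ref{eq:upper}) and (\ref{eq:lower}) differ by $O(\alpha^4)$. Here are two instances.
\begin{center}
\begin{tabular}{c|cccc}
$\alpha$ & Theorem \ref{th:LPT} & lower bound (\ref{eq:lower}) & upper bound (\ref{eq:upper}) & conjecture\\ \hline
$1/2$ & $0.200$ & $0.236$ & $0.250$ & $0.500$\\
$1/3$ & $0.143$ & $0.155$ & $0.158$ & $0.333$
\end{tabular}
\end{center}
For $\alpha<\frac12$, the upper bound lies below $\frac\alpha{1+2\alpha}$, so the additional hypothesis of \cite{TT} cannot be removed.

\begin{rque}
We do not close the gap between (\ref{eq:upper}) and (\ref{eq:lower}). Nor do we decide the conjecture, when $d\ge2$, for fluxes of class $C^{1+1/\alpha}$ or smoother.
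\end{rque}

\paragraph{Plan of the paper.} Section \ref{s:one} derives Theorem \ref{th:oned} from Compensated Integrability. Section \ref{s:multi} proves (\ref{eq:lower}). It keeps from \cite{Ser} only the pairing of a flow with shifted copies, the shifts now acting on $u$ as well as on $x$. Section \ref{s:ex} builds the examples behind Theorem \ref{th:false} and (\ref{eq:upper}).

\section{Compensated Integrability in one dimension}\label{s:one}

Throughout the paper we use the standard facts about (\ref{eq:scl}) found in \cite{Daf}: uniqueness, comparison, $L^1$-contraction, finite speed of propagation, convergence of the viscosity method, and Oleinik's jump condition. We also use the kinetic formulation of \cite{LPT}. Set ${\bf A}(v)=(v,A(v))$, $\ba=(1,a)$ and $\chi(x,v)=\one_{v<u(x)}$. Then
\begin{equation}\label{eq:kin}
\ba(v)\cdot\nabla_x\chi=\partial_vm_v,\qquad m_v:=-{\rm div}_x{\bf A}(\max(u,v))\ge0,
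\end{equation}
and the measure $m_v$ vanishes for $v\notin(0,1)$.

In this section the hypotheses are those of Theorem \ref{th:oned}. Notice that $q\ge\frac1\alpha>1$.

\subsection{Estimating a bump}

The tensor below is that of Tartar \cite{Tar} and of Serre and Silvestre \cite{SS}, restricted to a band of levels. The iteration is De Giorgi's, brought to conservation laws in \cite{Sil}.

\begin{prop}\label{p:bump}
There exists $c_0>0$ with the following property. Let $u$ be a solution such that $k\le u(0)\le k+W$, where $W\le2$, and such that $u(0)-k$ has compact support. If $|\{u(0)>k\}|\le c_0TW^q$, then $u(T)\le k+\frac W2$.
\end{prop}

\bepr
Write ${\sf m}(v,t)=\int(u(t)-v)_+dy$ for $v\ge k$. This is non-increasing in both arguments. Fix $0\le t_1<t_2$ and a band $I=[v_1,v_2]\subset[k,1]$. After a Galilean transformation, $a$ has zero mean over $I$. Put
$$\delta^2=\frac1{|I|}\int_Ia^2dv,\qquad V=\int_I|a'|\,dv,$$
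and form the positive semi-definite tensor
$$S=\one_{(t_1,t_2)}(t)\int_I\chi(x,v)\,\ba(v)\otimes\ba(v)\,dv.$$
Wherever $u\ge v_2$ in the strip, multi-linearity gives
$$\det S=\frac12\int_I\!\int_I\left[\det\begin{pmatrix}1&1\\a(v)&a(v')\end{pmatrix}\right]^2dv\,dv'=|I|^2\delta^2.$$
By (\ref{eq:kin}), the Divergence inside the strip is
$$\ba(v_2)m_{v_2}-\ba(v_1)m_{v_1}-\int_I\ba'(v)m_v\,dv.$$
For $v\in I$, the mass of $m_v$ in the strip is at most ${\sf m}:={\sf m}(v_1,t_1)$, and $|a(v)|\le V$. Taking into account the traces at $t_1$ and $t_2$, the two components of ${\rm Div}\,S$ have masses at most $C{\sf m}$ and $CV{\sf m}$. Theorem \ref{th:Serre} yields
\begin{equation}\label{eq:det}
|I|^2\delta^2\,\big|\{t_1<t<t_2,\ u\ge v_2\}\big|\le CV{\sf m}^2.
\end{equation}

Condition (\ref{eq:nd}) gives $\delta\ge c|I|^{1/\alpha}$. Let $r=|I|^{1/(\alpha\beta)}\le|I|$, and cut $I$ into pieces of length $\approx r$. On each piece, $a$ is within $Cr^\beta$ of a Taylor polynomial $\pi$, and $a'$ is within $Cr^{\beta-1}$ of $\pi'$. There we also have $\|\pi'\|_{L^1}\le Cr^{-1}\|\pi\|_{L^1}$. Hence
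$$V\le C|I|\,r^{-1}(\delta+r^\beta)\le C|I|\,r^{-1}\delta.$$
The measure in (\ref{eq:det}) is therefore at most $C{\sf m}^2|I|^{-q-2}$. Since $u-v_2\le W$, we get
$$(t_2-t_1)\,{\sf m}(v_2,t_2)\le CW(v_2-v_1)^{-q-2}\,{\sf m}(v_1,t_1)^2.$$
This is trivially true if $v_2>1$. Thus the numbers
$$X_j=\frac1{TW^{q+1}}\,{\sf m}\left(k+\tfrac W2(1-2^{-j}),\,T(1-2^{-j})\right)$$
satisfy $X_{j+1}\le C^{j+1}X_j^2$ and $X_0\le c_0$. They tend to zero if $c_0$ is small.
\enpr

\subsection{Estimating the number of peaks}

Let $u(0)$ be of bounded variation, and suppose that $u$ vanishes outside an interval of length $L$ for $t\le T$. Let $u^\eps$ be the solution with viscosity $\eps$ and the same data, $\eps$ running through a sequence. We may assume that the set $Y$ of continuity points of $u(T)$ at which $u^\eps(T)\to u(T)$ has full measure.

A {\em $w$-peak} is a triple $y^-<y<y^+$ in $Y$ such that
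$$u(T,y)>w+\max\{u(T,y^-),u(T,y^+)\}.$$
Let $N(w)$ be the largest number of $w$-peaks whose intervals $(y^-,y^+)$ are disjoint. Counting such undulations is an idea of Marconi \cite{Mar}, whose length estimate amounts here to a bound $w^{-q-1}$. We gain a factor $w$ by following each peak backwards while its height doubles.

\begin{prop}\label{p:peaks}
One has $N(w)\le CLT^{-1}w^{-q}$.
\end{prop}

\bepr
Take finitely many peaks $(y_j^-,y_j,y_j^+)$ with disjoint intervals. Choose levels $k_j>0$ with $u(T,y_j^\pm)<k_j<u(T,y_j)-w$. In the strip $[\frac T2,T]\times\R$, let $G_j^\eps$ be the union of the components of $\{u^\eps>k_j\}$ that meet $\{T\}\times(y_j^-,y_j^+)$. These sets are bounded, because $u^\eps$ tends to zero at infinity.

For small $\eps$ they are pairwise disjoint. Indeed, by the minimum principle, the component of $\{u^\eps<k_j\}$ containing $(T,y_j^\pm)$ reaches the line $t=\frac T2$. It thus contains a simple path from this point to that line. If $l\ne j$ and $k_l\ge k_j$, both $G_j^\eps$ and $G_l^\eps$ avoid the two paths, and one of the paths separates them.

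Set $b_j^\eps=(u^\eps-k_j)\one_{G_j^\eps}$ and $t_i=\frac T2(1+2^{-i/2})$ for $i\ge0$. The total variation of $b_j^\eps(t_i)$ is at most that of $u(0)$, and $0\le b_j^\eps\le u^\eps$. Along a subsequence, $b_j^\eps(t_i)$ converges in $L^1$ and almost everywhere to some $b_{j,i}\le u(t_i)$. For fixed $i$, the sets $\{b_{j,i}>0\}$ are disjoint up to null sets, and their total measure is at most $L$.

Let us compare $u^\eps$ on $G_j^\eps$ with the viscous solution that equals $k_j+b_j^\eps$ at time $t_{i+1}$. The latter is at least $k_j$, which is the value of $u^\eps$ on the lateral boundary. Hence it dominates $u^\eps$ on $G_j^\eps$ for $t\ge t_{i+1}$. In the limit, $k_j+b_{j,i}$ lies below the entropy solution issued from $k_j+b_{j,i+1}$, evaluated after a time $t_i-t_{i+1}$.

Now $\|b_{j,0}\|_\infty>w$, while $b_{j,i}\le1$. For each $j$ there is thus an $i$ such that
$$\|b_{j,i}\|_\infty>2^iw,\qquad\|b_{j,i+1}\|_\infty\le2^{i+1}w.$$
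Proposition \ref{p:bump} with $W=2^{i+1}w$ forces $|\{b_{j,i+1}>0\}|\ge cT2^{-i/2}(2^iw)^q$. A given $i$ therefore serves at most $CLT^{-1}2^{i(\frac12-q)}w^{-q}$ peaks. It remains to sum over $i$.
\enpr

\subsection{Proof of Theorem \protect\ref{th:oned}}

Let $J(w)$ be the largest number of pairs $y_1<y_1'\le y_2<y_2'\le\cdots$ in $Y$ such that $u(T,y_l')-u(T,y_l)>w$. Arrange such pairs in groups of $K$ consecutive ones. If $u(T)$ drops by more than $\frac w2$ between two successive pairs of a group, the group contains a $\frac w2$-peak. Otherwise $u(T)$ increases by more than $\frac{Kw}2$ across the group. Hence
$$J(w)\le K\left(1+N(w/2)+J(Kw/2)\right).$$
Since $q>1$, we may fix $K>2$ with $K(K/2)^{-q}\le\frac12$. As $J(w)=0$ for $w\ge1$, a downward induction gives $J(w)\le C(1+L/T)w^{-q}$. Decreasing pairs are counted in the same way. Applying this to the progressions $y+h{\mathbb Z}$, and integrating over $y\in(0,h)$, we obtain
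$$\big|\{y:\ |u(T,y+h)-u(T,y)|>w\}\big|\le C(1+L/T)\,h\,w^{-q}.$$
The variation of the data does not appear. Approximation and finite speed of propagation, with $L\approx R+T$, give (\ref{eq:oned}) for every solution.

Integrating in $w$, the increment $u(t,\cdot+h)-u(t)$ is locally $O(h^{1/q})$ in $L^1$, and $O((h|\log h|)^{1/q})$ in $L^q$. Finally, convolve (\ref{eq:scl}) in $y$ at scale $h$. The time derivative of the convolution is locally $O(h^{1/q-1})$ in $L^1$, so time increments are $O(h^{1/q})$ as well. \enpr

\section{A new estimate in several dimensions}\label{s:multi}

Here $A\in C^2$ satisfies (\ref{eq:nd}) with $\alpha\le\frac23$, and $a$ is extended to $\R$ as a bounded Lipschitz function. We start from an estimate
\begin{equation}\label{eq:Hs}
\|u(\cdot+z)-u\|_{L^1}\le C|z|^s,\qquad z\in\R^n,
\end{equation}
valid on compact sets for some $0<s<1$, and we improve it. By dilation, we may work on a unit cube $Q_0$. We may also assume that $u$ is defined, and satisfies (\ref{eq:Hs}), on a ball large enough to contain all the translates below. We fix an even mollifier $\varphi\ge0$, compactly supported and positive on the closed unit ball, and write $\varphi_\lambda=\lambda^{-n}\varphi(\cdot/\lambda)$.

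\subsection{Estimating the dissipation near the graph}

The proof of Theorem \ref{th:LPT} uses only the total mass of $m$. The next statement says that little of this mass sits at levels close to values that $u$ takes nearby. For $r=0$, the identity behind it is the kinetic form of the $L^1$-contraction, due to Perthame \cite{Per}.

\begin{prop}\label{p:shift}
Under (\ref{eq:Hs}), and for $w,\lambda$ in a bounded range,
$$\lambda^{-n}\int_{Q_0}\int_{|v-u(x)|\le w}m_v(B(x,\lambda))\,dv\,dx\le Cw\left(\lambda^s+\frac{w^2}\lambda\right).$$
\end{prop}

\bepr
Let $F=\chi*\varphi_\lambda$ and $M(\cdot,v)=m_v*\varphi_\lambda$, so that $\ba\cdot\nabla F=\partial_vM$. At each $x$, the function $M$ is Lipschitz in $v$ with compact support. Also $\nu=-\partial_vF$ is the law of $u(x')$ when $x'$ has density $\varphi_\lambda(x-x')$.

For $0\le r\le w$, a superscript $r$ denotes evaluation at $v+r$. Two integrations by parts in $v$ give
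\begin{align*}
{\rm div}\int\ba^rF^r(1-F)\,dv={}&-\int\big(M(v+r)+M(v-r)\big)\,\nu(dv)\\
&-\int(\ba^r-\ba)\cdot F^r\nabla F\,dv.
\end{align*}
The field on the left is $O(\lambda^s)$ in $L^1$, because $F^r\le F$ and
$$\int F(1-F)\,dv=\frac12\iint|u(x')-u(x'')|\,\varphi_\lambda(x-x')\varphi_\lambda(x-x'')\,dx'dx''.$$
In the last term, write $F^r\nabla F=(F^r-F)\nabla F+\frac12\nabla(F^2)$. We have $|\ba^r-\ba|\le Cr$, $|\nabla F|\le C/\lambda$ and $\int(F-F^r)\,dv=r$. Hence the first part contributes $O(r^2/\lambda)$. The second part is the divergence of a field of size $O(r)$, and $r\le\lambda+r^2/\lambda$. Testing against a fixed cut-off $\phi\ge0$, we find
$$\int\phi(x)\int\big(M(x,v+r)+M(x,v-r)\big)\,\nu_x(dv)\,dx\le C\left(\lambda^s+\frac{w^2}\lambda\right).$$
Take $\phi=1$ on a large neighbourhood of $Q_0$, and integrate over $r\in(0,w)$. The claim follows, since $\varphi_\lambda*\varphi_\lambda\ge c\lambda^{-n}$ on $B(0,\lambda)$.
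\enpr

\subsection{Proof of the lower bound (\protect\ref{eq:lower})}

Define
$$\theta=\frac{2s}{1+s}\,,\qquad p(s)=1+\frac2\alpha-2\theta.$$
The inequality $s\,p(s)<1$ reads $\theta+\frac1\theta>1+\frac1\alpha$, which is equivalent to $s<s_*(\alpha)$. Assume that $s<s_*(\alpha)$. Since $s_*(\alpha)\le\frac13$, we have $\theta<\frac12$ and $p=p(s)>3$. We claim that, for $0<\eps<\frac13$ and $h=|z|$ small,
\begin{equation}\label{eq:boot}
\|u(\cdot+z)-u\|_{L^1(Q_0)}\le Ch^{(1-3\eps)/p}+Ch^{(1+\eps)s}|\log h|.
\end{equation}

This suffices. Let $\sigma$ be the supremum of the exponents in (\ref{eq:Hs}), which is positive by Theorem \ref{th:LPT}. If $\sigma<s_*(\alpha)$, choose $\eps$ with $(1-3\eps)/p(\sigma)>\sigma$, and then $s<\sigma$ close to $\sigma$. Both exponents in (\ref{eq:boot}) exceed $\sigma$, a contradiction.

\paragraph{Averaging over a band.} Write $\Delta f=f(\cdot+z)-f$ and $w_0=h^{(1-3\eps)/p}$. Fix a dyadic number $w\in[w_0,1]$ and set
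$$\lambda=w^{2-\theta},\qquad T=h^{1-\eps}w^{-1/\alpha},\qquad h'=h^{1+\eps}.$$
Then $w^2/\lambda=\lambda^s$. Moreover $h\le T\le w^{p-1/\alpha}\le\lambda$, because $\frac1\alpha\ge1+\theta$.

Cut $[0,1]$ into bands $I$ of length $w$. Choose smooth functions $0\le\psi_I\le2$, supported in $I$, with $\int\psi_I=w$ and $|\psi_I'|\le C/w$. With $f=(\Delta\chi)*\varphi_{h'}$, we split
$$\int\psi_I\,\Delta\chi\,dv=e_I+g_I+b_I,$$
where
$$e_I=\int\psi_I(\Delta\chi-f)\,dv,\qquad g_I=\int\psi_I\,\frac1T\int_0^Tf(x+r\ba(v),v)\,dr\,dv.$$
By (\ref{eq:Hs}), we have $\sum_I\|e_I\|_{L^1(Q_0)}\le Ch^{(1+\eps)s}$.

The term $g_I$ is treated as in the classical averaging lemma. Let $X(\zeta,v)$ be the Fourier transform in $x$ of $\phi\chi$, where $\phi$ is a cut-off equal to $1$ on the region in use. Since $\chi$ is an indicator function, (\ref{eq:Hs}) gives
$$\int_0^1\int_{|\zeta|\ge R}|X|^2d\zeta\,dv\le CR^{-s},\qquad R>0.$$
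The average over $r$ is a multiplier bounded by $\min\{1,2/(T|\ba(v)\cdot\zeta|)\}$. By (\ref{eq:nd}), the integral of its square over $v\in[0,1]$ is at most $C(T|\zeta|)^{-\alpha}$. Cauchy--Schwarz in $v$, and $2-\alpha>s$, yield
\begin{align*}
\sum_I\|g_I\|_{L^2(Q_0)}^2&\le C\int_0^1\!\int(T|\zeta|)^{-\alpha}\min\{1,h|\zeta|\}^2|X|^2d\zeta\,dv\\
&\le C(h/T)^\alpha h^s=Cwh^{s+\eps\alpha}.
\end{align*}
Note that $s\le\alpha$. Hence, off a set $Z$ of measure at most $Cw^{-1}h^{(1+\eps)s}$, all the $|e_I|$ and $|g_I|$ are at most $\frac w3$.

For the last term, put $\mu(\cdot,v)=(\Delta m_v)*\varphi_{h'}$, so that $\ba\cdot\nabla f=\partial_v\mu$. Integrating along the lines, and then by parts in $v$, we get
$$b_I=\int\!\!\int_0^T\left(1-\frac rT\right)\big(\psi_I'\,\mu+r\,\psi_I\,\ba'\cdot\nabla\mu\big)(x+r\ba(v),v)\,dr\,dv.$$
Let $Q$ be a cube of side $\lambda$, and $Q^*$ its neighbourhood of radius $C\lambda$. As $T\le\lambda$,
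\begin{equation}\label{eq:bI}
\int_Q|b_I|\,dx\le C\left(\frac Tw+\frac{T^2}{h'}\right)\int_Im_v(Q^*)\,dv\le C\,\frac{h^{1-3\eps}}{w^{2/\alpha}}\int_Im_v(Q^*)\,dv.
\end{equation}

\paragraph{Counting the bands.} Let $E=\{x\in Q_0\setminus Z:\ |\Delta u|\ge2w\}$. For $x\in E$, some band $I$ lies between $u(x)$ and $u(x+z)$, and is contained in $[u(x)-2w,u(x)+2w]$. Choosing such a band splits $E$ into sets $E_I$. On $E_I$ we have $|\int\psi_I\Delta\chi\,dv|=w$, whence $|b_I|\ge\frac w3$.

Cover $Q_0$ by a grid of cubes $Q$ of side $\lambda$. We bound one factor $|E_I\cap Q|$ by (\ref{eq:bI}), and view the other as an integral over $E_I\cap Q$. Proposition \ref{p:shift}, applied with $2w$ and $C\lambda$, then gives
$$\sum_{Q,I}\frac{|E_I\cap Q|^2}{|Q|}\le C\,\frac{h^{1-3\eps}}{w^{1+2/\alpha}}\cdot w\lambda^s=C\left(\frac{w_0}w\right)^pw\lambda^{-s}.$$

Let $u_Q$ be the mean of $u$ over $Q$, and let $H\ge w$. By (\ref{eq:Hs}), the points where $|u-u_Q|>H$ have total measure at most $C\lambda^s/H$. The other points of $E\cap Q$ involve at most $CH/w$ bands. By Cauchy--Schwarz,
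$$|E|\le C\,\frac{\lambda^s}H+C\left(\frac H{\lambda^s}\right)^{1/2}\left(\frac{w_0}w\right)^{p/2}.$$
The choice $H=\lambda^s(w/w_0)^{p/3}$ is allowed, since $\lambda^s=w^\theta\ge w$. We conclude that
$$\big|\{x\in Q_0:\ |\Delta u|\ge2w\}\big|\le C\left(\frac{w_0}w\right)^{p/3}+Cw^{-1}h^{(1+\eps)s}.$$
Multiply by $w$ and sum over the dyadic $w\ge w_0$. Since $p>3$, this gives (\ref{eq:boot}). \enpr

\section{Oscillating fluxes}\label{s:ex}

\subsection{Two tools}

We first need non-degenerate curves in any dimension. They are obtained at random, by the moment argument known as local nondeterminism \cite{Ber}.

\begin{prop}\label{p:rand}
Let $\beta>1$ and $0<\alpha<\frac1\beta$. Let $\bar a:[0,1]\to\R^d$ be continuous, with oscillation at most $R$, where $R\ge1$. There exists $G:\R\to\R^d$, supported in $[0,1]$, such that $\|G\|_{C^{1+\beta}}\le1$ and
$$[\bar a+G']_{\alpha,[0,1]}\le C(\alpha,\beta,d)\,R.$$
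\end{prop}

\bepr
Choose $\alpha'>\alpha$ and $\beta'>\beta$ with $\alpha'\beta'<1$. Let $\psi\in C_c^\infty(0,1)$ satisfy $\psi'=1$ on $[\frac14,\frac34]$. Let $J$ run through the intervals $2^{-j}[\frac l2,\frac l2+1]$ contained in $[0,1]$, with $j,l$ integers. Take independent vectors $X_J$, uniformly distributed in the unit ball, and set
$$G(v)=c\sum_J|J|^{1+\beta'}X_J\,\psi\left(\frac{v-\min J}{|J|}\right).$$
For $c$ small, the bound on the norm always holds.

Fix $(\tau,\xi)$ and put $b=\tau+\xi\cdot(\bar a+G')$. Given $0=v_0<v_1<\cdots<v_N<1$, let $r_i=\min\{v_i-v_{i-1},1-v_i\}$. There is an interval $J_i\subset(v_{i-1},1)$, of length $\approx r_i$, whose middle half contains $v_i$. The values $b(v_1),\ldots,b(v_{i-1})$ do not depend on $X_{J_i}$. Conditionally on all the other $X_J$, the event $|b(v_i)|\le\delta$ has probability at most
$$\min\{1,C\delta r_i^{-\beta'}\}\le C\delta^{\alpha'}r_i^{-\alpha'\beta'}.$$
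We use this for $i=N,\ldots,1$, and integrate in $v_N,\ldots,v_1$ in this order. We obtain
$${\mathbb E}\,\big|\{|b|\le\delta\}\big|^N\le C_N\delta^{\alpha'N}.$$

We may assume $|\bar a|\le R$. For each dyadic $\delta\le1$, there is a net of $C(R/\delta)^d$ pairs $(\tau,\xi)$ such that every set $\{|b|\le\delta\}$ lies in a set $\{|b|\le3\delta\}$ of the net. Take $N>d/(\alpha'-\alpha)$. The sum of $(\delta^{-\alpha}|\{|b|\le3\delta\}|)^N$, over all these $\delta$ and their nets, has expectation at most $CR^d\le CR^N$. Some realization therefore satisfies the claim.
\enpr

The second tool assembles one rough solution from a sequence of periodic ones.

\begin{prop}\label{p:glue}
Let $A\in C^2$ with $a(0)=0$, and let $0<s<1$ and $\eps>0$. Suppose that for each large $k$ there are a spatially periodic solution $u^k$ with values in $[0,2^{-k}]$, and a vector $z_k\ne0$. Suppose that $|z_k|$ and the periods are $O(2^{-\eps k})$, and that for $0\le t\le1$ the mean of $|u^k(t,\cdot+z_k)-u^k(t)|$ is at least $c\,2^{\eps k}|z_k|^s$.

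Then some compactly supported solution lies outside $W^{s,1}_{loc}((0,\infty)\times\R^d)$, and outside $W^{s,1}(\R^d)$ at each time $t\in[0,1]$.
\end{prop}

\bepr
Take cubes $Q_k$ of side $k^{-2}$, whose doubles are disjoint and lie in a bounded set. On $[0,2^{-k}]$ the wave speeds are $O(2^{-k})$. Hence, for $k\ge k_0$ and $t\le1$, the solution issued from $u^k(0)\one_{Q_k}$ is supported in $2Q_k$ and equals $u^k$ on $\frac12Q_k$. The sum $u$ of these functions is a solution for $t\le1$, which we continue afterwards. For large $k$ it satisfies
$$|z_k|^{-s}\|u(t,\cdot+z_k)-u(t)\|_{L^1}\ge c\,k^{-2d}2^{\eps k},\qquad0\le t\le1.$$
The right-hand side is unbounded, which excludes both kinds of regularity.
\enpr

\subsection{Plane waves: proof of Theorem \protect\ref{th:false}}

We may assume $s<1$. Increasing $\beta$ slightly, we may also assume that $\beta>1$ is not an integer. Since $sq>1$, there is a $\mu\in(\alpha\beta,1)$ with $s\big(\frac{1+\beta}\mu-1\big)>1$. Let $G$ be given by Proposition \ref{p:rand} with $\bar a=0$.

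For $H=2^{-k}$, $k\ge0$, cut $[\frac H2,H]$ into equal intervals $J$ of length $w\approx H^{1/\mu}$. On each of them set
$$A(v)=w^{1+\beta}G\left(\frac{v-\min J}w\right).$$
Then $A\in C^{1+\beta}$ and $a(0)=0$. By scaling, $[a]_{\alpha,J}\le Cw^{1-\alpha\beta}$. Hence
$$[a]_{\alpha,[\frac H2,H]}\le CHw^{-\alpha\beta}\approx H^{1-\alpha\beta/\mu}.$$
This is summable in $k$, which proves (\ref{eq:nd}).

On $[0,H]$ the flux is bounded by $\eta:=CH^{(1+\beta)/\mu}$. Put $\lambda=8\eta/H$, and let $u^k$ be the solution with data $\frac H2(1+\sin\frac{y_1}\lambda)$. The mean of $u^k\sin\frac{y_1}\lambda$ is initially $\frac H4$. By (\ref{eq:scl}), its time derivative is at most $\eta/\lambda=\frac H8$ in absolute value. It thus stays above $\frac H8$ for $t\le1$. Consequently, with $z_k=\pi\lambda e_1$, the mean of $|u^k(t,\cdot+z_k)-u^k(t)|$ is at least $\frac H4$. Since $|z_k|\approx H^{(1+\beta)/\mu-1}$, Proposition \ref{p:glue} applies. \enpr

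\begin{rque}\label{r:expl}
Let $d=1$ and $A(v)=v^5\sin\frac1v$, which is of class $C^2$. For $H$ small and $v\in[\frac H2,H]$, view $H^{-3}a$ as a function $f$ of $1/v$. Then $|f'|+|f''|\ge c$ and $|f'''|\le C$. So the set $\{|\tau+a|\le\delta\}$ meets $[\frac H2,H]$ in measure at most $CH\min\{1,(\delta/H^3)^{1/2}\}$. Summing over dyadic $H$, the flux is non-degenerate of order $\frac13$ near $0$. The argument above, with $\eta=H^5$, excludes every $s>\frac14$.
\end{rque}

\subsection{Corrugated shocks: proof of the upper bound (\protect\ref{eq:upper})}

We now resolve a plane wave into a staircase of small stationary shocks, and corrugate these in the direction $y_2$. Let $s<1$ satisfy $s(1+\frac2\alpha-2\alpha)>1$. Choose $\mu\in(\alpha,1)$ close to $\alpha$, and then $\beta\in(1,2)$ close to $1$, so that
\begin{equation}\label{eq:par}
s\left(1-2\mu+\frac{1+\beta}\mu\right)>1,\qquad\beta\gamma<\mu,\qquad\hbox{where }\ \gamma:=\alpha\beta+\beta-1.
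\end{equation}
Fix also $0<\eps<1-\frac\gamma\mu$.

We need two auxiliary functions. Define $g$ on $[0,1]$ by
$$g(0)=g'(0)=0,\qquad g''(v)={\rm sgn}(\cos2\pi v)\,|\sin4\pi v|^{\beta-1}.$$
Then $g(v)=g(1-v)\approx\min\{v,1-v\}^{1+\beta}$. On each quarter of $[0,1]$ we have $|g'(v)-g'(v')|\ge c|v-v'|^\beta$. Since $\beta\gamma<1$, it follows that
\begin{equation}\label{eq:g}
\sup_\tau\int_0^1|\tau+g'|^{-\gamma}dv<\infty.
\end{equation}
Next, Proposition \ref{p:rand} provides a $1$-Lipschitz curve $\Gamma:[0,1]\to\R^{d-1}$ with $[\Gamma]_{1-\eps,[0,1]}<\infty$. For any integer $N$, the points $p_j=N\Gamma(j/N)$, $0\le j\le N$, satisfy $|p_{j+1}-p_j|\le1$. A slab of bounded width contains at most $CN^\eps$ of them.

\paragraph{The flux on a block.} For $k$ large, cut the block $[v_-,v_+]=[2^{-k-1},2^{-k}]$ into three parts of length $H$. Cut the middle part into $2N$ consecutive intervals $I_0,I_0',\ldots,I_{N-1},I_{N-1}'$ of length $w\approx H^{1/\mu}$. The letter $I$ stands for any of these intervals or for one of the two outer parts.

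We define a preliminary flux $\bar A$, with derivative $\bar a$. On each $I$, its first component is
$$\bar A_1(v)=w^{1+\beta}g\left(\frac{v-\min I}{|I|}\right).$$
The vector $(\bar a_2,\ldots,\bar a_d)$ equals $w^\beta p_j$ on $I_j$. It passes from $w^\beta p_j$ to $w^\beta p_{j+1}$ on $I_j'$, by a fixed smooth profile which is flat at both ends. On the outer parts it is extended by constants. Thus $\bar A''$ is continuous, is $O(w^{\beta-1})$, and vanishes at $v_\pm$.

Let $\rho=w^{1/\mu}$. Put $\rho_I=\rho$ if $I$ is one of the $I_j$, and $\rho_I=w$ otherwise. With a small constant $c_1$, define
$$\ell(v)=c_1\rho_I\,\frac{{\rm dist}(v,\partial I)}{|I|}\,,\qquad v\in I.$$
Partition the interior of each $I$ into intervals $J$ on which $|J|\le\ell\le C|J|$. Rescale $J$ to $[0,1]$, and apply Proposition \ref{p:rand} to $|J|^{-\beta}\bar a$, with $R=|J|^{1-\beta}$. Scaling back, we get a function $P$ on the block such that, on each $J$,
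\begin{equation}\label{eq:P}
|P^{(i)}|\le|J|^{1+\beta-i}\quad(i=0,1,2),\qquad[\bar a+P']_{\alpha,J}\le C|J|^{1-\gamma}.
\end{equation}
The function $P$ is of class $C^2$, and vanishes with $P'$ and $P''$ at the ends of every $I$. For $c_1$ small, we also have
\begin{equation}\label{eq:cone}
|P|\le\frac12\left(\frac{\rho_I}w\right)^{1+\beta}\bar A_1\qquad\hbox{on }I.
\end{equation}

The flux $A$ is defined by $A(0)=A'(0)=0$ and by $A''=(\bar A+P)''$ on each block. It is of class $C^2$ on some interval $[0,2^{-k_0}]$, which may be rescaled to $[0,1]$ at the end. On a given block, a Galilean transformation lets us assume that $A=\bar A+P$.

\paragraph{Non-degeneracy.} Fix $(\tau,\xi)$ with $|\xi|=1$. Set $\bar b=\tau+\xi\cdot\bar a$ and $b=\bar b+\xi\cdot P'$. For each $J$ we have
$$\delta^{-\alpha}\big|\{v\in J:\ |b|\le\delta\}\big|\le|J|+C\int_J(|\bar b|+\ell)^{-\gamma}dv.$$
Indeed, if $\min_J|\bar b|\le2|J|$, then $|\bar b|+\ell\approx|J|$ on $J$, and we use (\ref{eq:P}). Otherwise $|b|\approx|\bar b|+\ell$ on $J$, and we use $\one_{|b|\le\delta}\le\delta^\alpha(1+|b|^{-\gamma})$.

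Let us estimate the integral of $(|\bar b|+\ell)^{-\gamma}$ over the block. We always have $\int_I\ell^{-\gamma}\le C|I|\rho_I^{-\gamma}$. The intervals other than the $I_j$ therefore contribute $O(Hw^{-\gamma})$. For the $I_j$ there are two cases.
\begin{itemize}
\item If $|\xi_1|\ge\frac12$, each $I_j$ contributes $O(w^{1-\beta\gamma})$, by (\ref{eq:g}).
\item If $|\xi_1|<\frac12$, then $|\bar b|\ge w^\beta$ on $I_j$ unless $p_j$ lies in a certain slab of bounded width. So each $I_j$ again contributes $O(w^{1-\beta\gamma})$, apart from $O(N^\eps)$ of them, which contribute $O(w\rho^{-\gamma})$ each.
\end{itemize}
Altogether,
$$[a]_{\alpha,[v_-,v_+]}\le C\left(w^{\mu-\beta\gamma}+w^{1-\gamma/\mu-\eps}\right).$$
Both exponents are positive, so this is summable in $k$. Hence (\ref{eq:nd}) holds.

\paragraph{The staircase.} By (\ref{eq:cone}), $A_1$ is non-negative on the block and vanishes at the ends of every $I$. Moreover,
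$$A_1(v)\le\sigma\min\{v-v_-,v_+-v\},\qquad\sigma:=C\,\frac{w^{1+\beta}}H\,.$$
Put $\Lambda=4\sigma$ and $l=\Lambda/N$. Let $\bar u(t,y_1)$ be the solution whose data are $3\Lambda$-periodic and defined as follows. They equal $v_-$ on $(-\Lambda,0)$ and $v_+$ on $(\Lambda,2\Lambda)$. On the slab $jl<y_1<(j+1)l$, where $0\le j<N$, they equal $\min I_j$ in the left half and $\max I_j$ in the right half.

The function $v_+-\bar u\ge0$ is conserved, with a flux bounded by $\sigma(v_+-\bar u)$. Hence $\bar u=v_+$ for $\Lambda+\sigma t<y_1<2\Lambda-\sigma t$. Likewise, $\bar u=v_-$ for $-\Lambda+\sigma t<y_1<-\sigma t$.

Restrict $\bar u$ to $-\frac\Lambda2<y_1<\frac{3\Lambda}2$, and extend it by these two constants. For $t\le1$, this is a solution with non-decreasing data. Each initial jump joins two zeros of $A_1\ge0$, so it is an admissible stationary shock. By uniqueness, $\bar u$ is stationary on the slabs for $t\le1$.

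\paragraph{The corrugation.} Let $h=2l(\rho/w)^{1+\beta}$, and let $\sigma_j$ be the constant value of $\bar a_2$ on $I_j$. In the $j$th slab, and in its periodic copies, replace the flat shock by the surface
$$y_1=\left(j+\frac12\right)l+\frac l4\sin\frac{2\pi(y_2-\sigma_jt)}h\,,$$
keeping the same two states. In the frame moving with velocity $\sigma_je_2$, the first two components of the flux on $I_j$ are $A_1$ and $P_2$, up to a constant. Both vanish at the two states, which is the Rankine--Hugoniot condition. Oleinik's condition requires $A_1-\kappa P_2\ge0$ on $I_j$, where $\kappa$ is the slope of the surface. Since $|\kappa|\le(w/\rho)^{1+\beta}$, this follows from (\ref{eq:cone}).

The entropy inequalities are local, and nothing has changed near the faces of the slabs. We have thus built a periodic solution $u^k$ for $t\le1$. With $z_k=\frac h2e_2$, the mean of $|u^k(t,\cdot+z_k)-u^k(t)|$ is at least $cw$, while
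$$h\approx\frac{w^{1+\beta}}H\cdot\frac wH\cdot\left(\frac\rho w\right)^{1+\beta}\approx w^{1-2\mu+(1+\beta)/\mu}.$$
By (\ref{eq:par}), Proposition \ref{p:glue} applies. Therefore $s_d(\alpha)\le(1+\frac2\alpha-2\alpha)^{-1}$, which is (\ref{eq:upper}). This completes the proof of Theorem \ref{th:multi}. \enpr

\begin{thebibliography}{99}

\bibitem{Ber} S. M. Berman. Local nondeterminism and local times of Gaussian processes. {\em Indiana Univ. Math. J.} {\bf 23} (1973), 69--94.

\bibitem{BGJ} C. Bourdarias, M. Gisclon, S. Junca. Fractional $BV$ spaces and applications to scalar conservation laws. {\em J. Hyperbolic Differ. Equ.} {\bf 11} (2014), 655--677.

\bibitem{Daf} C. M. Dafermos. {\em Hyperbolic Conservation Laws in Continuum Physics}, 4th ed. Springer, 2016.

\bibitem{DW} C. De Lellis, M. Westdickenberg. On the optimality of velocity averaging lemmas. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 20} (2003), 1075--1085.

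\bibitem{GL} B. Gess, X. Lamy. Regularity of solutions to scalar conservation laws with a force. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 36} (2019), 505--521.

\bibitem{Jab} P.-E. Jabin. Some regularizing methods for transport equations and the regularity of solutions to scalar conservation laws. {\em S\'eminaire \'Equations aux D\'eriv\'ees Partielles} 2008--2009, \'Ecole Polytechnique, 2010.

\bibitem{Jun} S. Junca. High frequency waves and the maximal smoothing effect for nonlinear scalar conservation laws. {\em SIAM J. Math. Anal.} {\bf 46} (2014), 2160--2184.

\bibitem{LPT} P.-L. Lions, B. Perthame, E. Tadmor. A kinetic formulation of multidimensional scalar conservation laws and related equations. {\em J. Amer. Math. Soc.} {\bf 7} (1994), 169--191.

\bibitem{Mar} E. Marconi. Regularity estimates for scalar conservation laws in one space dimension. {\em J. Hyperbolic Differ. Equ.} {\bf 15} (2018), 623--691.

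\bibitem{Per} B. Perthame. Uniqueness and error estimates in first order quasilinear conservation laws via the kinetic entropy defect measure. {\em J. Math. Pures Appl.} {\bf 77} (1998), 1055--1064.

\bibitem{Ser} D. Serre. Mixed determinants, Compensated Integrability and new {\em a priori} estimates in Gas dynamics. Preprint, arXiv, February 2023.

\bibitem{SS} D. Serre, L. Silvestre. Multi-dimensional Burgers equation with unbounded initial data: well-posedness and dispersive estimates. {\em Arch. Ration. Mech. Anal.} {\bf 234} (2019), 1391--1411.

\bibitem{Sil} L. Silvestre. Oscillation properties of scalar conservation laws. {\em Comm. Pure Appl. Math.} {\bf 72} (2019), 1321--1348.

\bibitem{TT} E. Tadmor, T. Tao. Velocity averaging, kinetic formulations, and regularizing effects in quasi-linear PDEs. {\em Comm. Pure Appl. Math.} {\bf 60} (2007), 1488--1521.

\bibitem{Tar} L. Tartar. Compensated compactness and applications to partial differential equations. In {\em Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV}, Pitman, 1979, 136--212.

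\bibitem{Ann} {\em Proof of Lions-Perthame-Tadmor conjecture and Jabin's conjecture on regularity for scalar conservation laws in higher dimension}. Preprint, arXiv:1810.05861.

\end{thebibliography}

\end{document}
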